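\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\norm}[1]{\left\Vert {#1}\right\Vert}
\newcommand{\avg}[1]{\langle {#1}\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Apup}{{A_p^{\uparrow}}}
\newcommand{\Aqup}{{A_q^{\uparrow}}}
\newcommand{\Atwoup}{{A_2^{\uparrow}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The Sharp One-Sided $A_2$ Theorem in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the one-sided $A_2$ theorem in every dimension. If a Calder\'on--Zygmund operator on $\R^d$ has a Dini-continuous kernel that vanishes for $x_d<y_d$, then its norm on $L^p(w)$ is at most a constant times $[w]_{\Apup}^{\max\{1,1/(p-1)\}}$, and the exponent is optimal. This was known for $d=1$. If the kernel may jump across $x_d=y_d$ and $d\ge2$, we show that $\Apup$ does not even imply the weak-type inequality, which answers a question of Green, Petrov and Wick. For such kernels the condition $\Aqup$, for any $q<p$, gives a linear bound. We also characterize the weights for which all one-sided operators with H\"older-continuous kernels are bounded.
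\end{abstract}

\maketitle

\section{Introduction}
A Calder\'on--Zygmund operator (CZO) on $\R^d$ is called upward-mapping, or causal, if its kernel $K(x,y)$ vanishes when $x_d<y_d$. Such an operator never moves mass downward, so a weighted estimate for it should allow the weight to decay arbitrarily fast in the upward direction. The natural condition compares the upper half $I^+$ of a cube with its lower half $I^-$:
\[ [w]_{\Apup}=\sup_I\,\avg{w}_{I^+}\avg{\sigma}_{I^-}^{p-1}<\infty,\qquad \sigma=w^{1-p'}. \]
On the line, this condition was introduced by Sawyer \cite{sawyer} for the one-sided maximal function. Aimar, Forzani and Mart\'in-Reyes \cite{afm} showed that it is sufficient for one-sided singular integrals.

The one-sided $A_2$ conjecture asks for the analogue of Hyt\"onen's theorem \cite{hytonen12}: a bound on $L^2(w)$ that is linear in $[w]_{\Atwoup}$. Chen, Han and Lacey \cite{chl} formulated it and proved it for one-sided martingale transforms. For CZOs on the line, Green, Petrov and Wick \cite{gpw} obtained the bound $[w]_{\Atwoup}(1+\log[w]_{\Atwoup})$. The logarithm was recently removed, for Dini kernels and with the sharp exponent for every $p$, by Lerner \cite{lerner26} and independently by Wu and Xie \cite{wuxie}. The latter authors also proved a mixed $A_p$--$A_\infty$ bound.

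All of these results are one-dimensional. For $d\ge2$, the causal sparse bounds of Hyt\"onen and Ros\'en \cite{hr} do not reach the class $\Atwoup$, and it is asked in \cite{gpw} whether this class describes the boundedness of upward-mapping CZOs even qualitatively. The definition in \cite{gpw} requires smoothness of the kernel only in the region $x_d>y_d$. We call the operator \emph{standard} if the smoothness estimate also holds across $x_d=y_d$, so that it is a CZO in the usual sense. On the line every upward-mapping CZO is standard. In higher dimensions the two classes behave differently. Our main result proves the conjecture for standard operators. Below, $T_*$ is the maximal truncation and $[\,\cdot\,]_\infty$ is the weak Fujii--Wilson constant \eqref{e:FW}.

\begin{theorem}\label{thm:A2}
Let $d\ge1$, $1<p<\infty$, and let $T$ be a standard upward-mapping CZO on $\R^d$ with a Dini modulus of continuity. For every $w\in\Apup$,
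\begin{equation}\label{e:A2}
\norm{T}_{L^p(w)}+\norm{T_*}_{L^p(w)}\lesssim [w]_{\Apup}^{1/p}\left([\sigma]_\infty^{1/p}+[w]_\infty^{1/p'}\right)\lesssim [w]_{\Apup}^{\max\{1,\frac1{p-1}\}}.
\end{equation}
The last exponent is optimal. In particular, $\norm{T}_{L^2(w)}\lesssim[w]_{\Atwoup}$.
\end{theorem}

For the wider class the question in \cite{gpw} has a negative answer, and the failure occurs only at the critical exponent. Given a H\"older-continuous function $\Omega$ of mean zero on the closed upper unit hemisphere, put
\[ T_\Omega f(x)=\mathrm{p.v.}\int_{y_d<x_d}\Omega\Big(\frac{x-y}{|x-y|}\Big)\frac{f(y)}{|x-y|^d}\,dy. \]
This operator is bounded on $L^2$ by \cite{cz}, and so it is an upward-mapping CZO. The causal half of the Beurling transform is an example. We write $x=(x',x_d)$.

\begin{theorem}\label{thm:jump}
Let $1<p<\infty$.
\begin{itemize}
\item[(a)] If $1\le q<p$, every upward-mapping CZO satisfies $\norm{T}_{L^p(w)}+\norm{T_*}_{L^p(w)}\lesssim[w]_{\Aqup}$.
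\item[(b)] If all upward-mapping CZOs with a H\"older modulus are bounded on $L^p(w)$, then $w\in\Apup$.
\item[(c)] Let $d\ge2$. The weight $w(x)=e^{-x_d}(1+|x'|)^{1-d-p}$ belongs to $\Apup$, but $T_\Omega$ does not map $L^p(w)$ boundedly into $L^{p,\infty}(w)$ unless $\Omega$ vanishes on the equator.
\end{itemize}
\end{theorem}

If $\Omega$ vanishes on the equator, then $T_\Omega$ is standard. Thus each $T_\Omega$ either satisfies the sharp bound \eqref{e:A2} or is unbounded for some $\Apup$ weight. For standard operators we can also identify the admissible weights. Let $[w]_{p,\gamma}$ be the characteristic \eqref{e:lag}, in which the two halves of the cube are separated by a gap of relative size $2\gamma$.

\begin{theorem}\label{thm:char}
Let $1<p<\infty$. All standard upward-mapping CZOs with a H\"older modulus are bounded on $L^p(w)$ if and only if
\begin{equation}\label{e:char}
\sup_{0<\gamma<1/2}\gamma^\eta\,[w]_{p,\gamma}<\infty\qquad\text{for every }\eta>0.
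\end{equation}
For $d\ge2$ this condition is strictly weaker than $w\in\Apup$.
\end{theorem}

The proofs in \cite{gpw,lerner26,wuxie} use weighted maximal inequalities on the line. When $d\ge2$, the maximal operator over lower half-cubes can be unbounded on $L^p(w)$ for $w\in\Apup$ (Section \ref{ss:counter}), so we work directly with each $p$ and do not extrapolate. The first step is a pointwise bound
\[ |Tf|+T_*f\lesssim|f|+\sum_{k\ge0}\theta_k\sum_{Q\in\mathcal Q}\ \sum_{B\in\mathcal P_k(Q)}\Big(\frac1{|Q|}\int_{B^\flat}|f|\Big)\chi_B. \]
Here $\mathcal P_k(Q)$ cuts the cube $Q$ into $2^k$ horizontal plates, the box $B^\flat$ lies strictly below $B$, and $\theta_k$ is the size of the kernel at angle $2^{-k}$ from the horizontal. The family $\mathcal Q$ need not be sparse, but it becomes a Carleson family once the size of the averages of $|f|$ is fixed. The second and main step bounds the $k$-th term \emph{uniformly in $k$}. It rests on a counting argument: only a few similar plates above a given base can nearly saturate the $\Apup$ condition.

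Several tools come from the two-sided theory. The stopping time on balanced cubes is that of Lacey \cite{lacey17}, in the form given by Lerner \cite{lerner16}. Sorting by the local $A_p$ product goes back to \cite{lpr} and was used for one-sided weights in \cite{chl}. We use parallel stopping families as presented in \cite{hytonen14}, and the form of the mixed bound is that of \cite{hl}. A Carleson estimate for stopping intervals at a fixed level, related to our Lemma \ref{l:unbal}, appears on the line in \cite[Lemma 2.4]{wuxie}.

For kernels with a jump, Theorem \ref{thm:jump} places the admissible weights between $\bigcup_{q<p}\Aqup$ and $\Apup$; we do not describe that class exactly. We also do not consider the coordinatewise ordering of $\R^d$, which leads to different problems \cite{fmo,wang}.

\section{Preliminaries}
We write $x<y$ when $x_d<y_d$. Cubes and boxes have sides parallel to the axes, and $cP$ is the concentric dilate of a box $P$. For $u\ge0$ we put $u(E)=\int_Eu$, $\avg{u}_E=u(E)/|E|$ and $\avg{g}_{u,E}=u(E)^{-1}\int_Egu$. The uncentered maximal operator over cubes is $M$.

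\begin{definition}\label{def:cz}
Let $\omega\ge0$ be nondecreasing with $\int_0^1\omega(t)\,dt/t<\infty$. An \emph{upward-mapping CZO} is a bounded linear operator $T$ on $L^2(\R^d)$ such that $Tf(x)=\int K(x,y)f(y)\,dy$ for compactly supported $f$ and almost every $x\notin\supp f$, where
\begin{itemize}
\item[1.] $K(x,y)=0$ for $x<y$;
\item[2.] $|K(x,y)|\le C_K|x-y|^{-d}$;
\item[3.] whenever $|z|\le\frac12|x-y|$, $x>y$ and $x+z>y$,
\begin{equation}\label{e:smooth}
|K(x,y)-K(x+z,y)|+|K(x,y)-K(x,y-z)|\le\omega\Big(\frac{|z|}{|x-y|}\Big)\frac1{|x-y|^d}.
\end{equation}
\end{itemize}
The operator is \emph{standard} if \eqref{e:smooth} holds for all $x\ne y$ and $|z|\le\frac12|x-y|$. It has a \emph{H\"older modulus} if $\omega(t)=Ct^\ep$ for some $\ep>0$.
\end{definition}

As usual, $T_*f(x)=\sup_{r>0}|\int_{|x-y|>r}K(x,y)f(y)\,dy|$. Operator norms on $L^p(w)$ are computed on the dense class of bounded, compactly supported functions. Implicit constants may depend on $d$, $p$, $q$, $C_K$, $\omega$ and $\norm{T}_{L^2}$.

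The size of the kernel near horizontal directions is measured by $\theta_0=1$ and
\[ \theta_k=\sup\left\{|x-y|^d|K(x,y)|:\ 0<x_d-y_d\le2^{3-k}|x-y|\right\},\qquad k\ge1, \]
with $\sup\varnothing=0$. This sequence is always bounded. If $T$ is standard, take $z=-2(x_d-y_d)e_d$ in \eqref{e:smooth}. Then $K(x+z,y)=0$, and we obtain
\begin{equation}\label{e:theta}
\theta_k\le\omega(2^{4-k})\quad(k\ge5),\qquad\text{so that}\qquad\sum_k\theta_k<\infty.
\end{equation}
This is the only way in which we use that $T$ is standard.

\begin{definition}
A \emph{weight} is a locally integrable function that is positive almost everywhere. For a cube $I$ with center $c$ and $0\le\gamma<\frac12$, let $I^\pm_\gamma=\{x\in I:\pm(x_d-c_d)>\gamma\ell(I)\}$ and $I^\pm=I_0^\pm$. For a weight $w$, $1<p<\infty$ and $\sigma=w^{1-p'}$, set
\begin{equation}\label{e:lag}
[w]_{p,\gamma}=\sup_I\Big(\frac2{|I|}\Big)^pw(I^+_\gamma)\,\sigma(I^-_\gamma)^{p-1}.
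\end{equation}
Thus $[w]_{\Apup}=[w]_{p,0}$. We also set $[w]_{A_1^\uparrow}=\sup_I\avg{w}_{I^+}\norm{w^{-1}}_{L^\infty(I^-)}$.
\end{definition}

The gap $\gamma$ plays the role of the time lag in the parabolic theory \cite{ks}. If any $[w]_{p,\gamma}$ is finite, then $\sigma$ is a weight. Moreover, $1\le[w]_{\Apup}\le[w]_{\Aqup}$ for $q<p$. The final bound in \eqref{e:A2} extends to functions $w$ that vanish on an upper half-space, if the supremum in \eqref{e:lag} runs over all cubes and $0\cdot\infty=0$. Indeed, $[w+\ep]_{\Apup}\le[w]_{\Apup}+1$, and one can let $\ep\to0$.

For a weight $u$ we use the weak Fujii--Wilson constant (cf.\ \cite{aht}) and the entropy on a box $P$:
\begin{equation}\label{e:FW}
[u]_\infty=\sup_{J\text{ cube}}\frac1{u(5J)}\int_JM(u\chi_J),\qquad\Ent(u,P)=\int_Pu\log\Big(e+\frac u{\avg{u}_P}\Big).
\end{equation}
Lebesgue differentiation gives $[u]_\infty\ge5^{-d}$. We need both halves of the $L\log L$ theorem \cite{stein}. If $J$ is a cube, $P$ is a box, and $\mathcal M$ is a sublinear operator whose weak $(1,1)$ and $L^\infty$ norms are at most one, then
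\begin{equation}\label{e:LlogL}
\Ent(u,J)\lesssim\int_JM(u\chi_J)\le[u]_\infty u(5J),\qquad\int_P|\mathcal M(u\chi_P)|\lesssim\Ent(u,P).
\end{equation}

\begin{lemma}\label{l:FW}
For $1<p<\infty$ we have $[\sigma]_\infty\lesssim[w]_{p,1/6}^{p'-1}$ and $[w]_\infty\lesssim[w]_{p,1/6}$.
\end{lemma}
\begin{proof}
Put $H=[w]_{p,1/6}$. Let $P\subset J$ be cubes and let $\tilde P=P+2\ell(P)e_d\subset5P\subset5J$. Up to null sets, $P\subset I^-_{1/6}$ and $\tilde P\subset I^+_{1/6}$ for a cube $I$ of side $3\ell(P)$. By Jensen's inequality, for $x\in P$,
\[ \avg{\sigma}_P\lesssim H^{p'-1}\avg{w}_{\tilde P}^{1-p'}\le H^{p'-1}\avg{\sigma^{1/2}}_{\tilde P}^2\lesssim H^{p'-1}M(\sigma^{1/2}\chi_{5J})(x)^2. \]
Take the supremum over $P\ni x$, integrate over $J$, and use the $L^2$ bound for $M$. For the second estimate, translate downward and start from $\avg{w}_P\lesssim H\avg{\sigma}_{\tilde P}^{1-p}\le H\avg{w^{1/2}}_{\tilde P}^2$.
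\end{proof}

\section{Pointwise domination: setup and the easy parts}
In this section $T$ is any upward-mapping CZO, $f$ is bounded with compact support, and $h=|f|$. Away from the support of its argument, $T$ is always understood as the kernel integral.

\subsection{Cubes and plates}
Let $\mathcal D$ be the usual grid of half-open dyadic cubes. A subfamily is \emph{$\Lambda$-Carleson} if, for each $P\in\mathcal D$, its members $Q\subset P$ satisfy $\sum|Q|\le\Lambda|P|$.

A \emph{$k$-plate} is a box $B=B'\times[t,t+\tau)$ whose base $B'\subset\R^{d-1}$ is a cube of side $\ell(B)=2^k\tau$. We call $\ell(B)$ its width and $\tau(B)=\tau$ its thickness. When $d=1$ the base is a point and the width is still defined to be $2^k\tau$. Put
\[ B^\flat=3B'\times[t-3\tau,t-\tau). \]
Each $Q\in\mathcal D$ is the disjoint union of $2^k$ $k$-plates of width $\ell(Q)$, and $\mathcal P_k(Q)$ denotes this family. In particular $Q$ is a $0$-plate, so $Q^\flat$ is defined. For $x\in Q$, let $Q_x$ be the child of $Q$ containing $x$, and set
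\[ D_Q(x)=\int_{3Q\setminus3Q_x}|K(x,y)|h(y)\,dy,\qquad\Delta_Q=\sum_{k\ge0}\theta_k\sum_{B\in\mathcal P_k(Q)}\frac{h(B^\flat)}{|Q|}\chi_B. \]
We claim that
\begin{equation}\label{e:DQ}
D_Q\lesssim\Delta_Q\quad\text{on }Q.
\end{equation}
Let $B_k=Q'\times[t_k,t_k+\tau_k)\in\mathcal P_k(Q)$ contain $x$. The numbers $t_k-\tau_k$ increase from the height of the bottom of $3Q$ to $x_d$, and $t_{k-1}-\tau_{k-1}\ge t_k-3\tau_k$. Hence the boxes $B_k^\flat$, $k\ge1$, cover $\{y\in3Q:y<x\}$. If $y\in B_k^\flat\setminus3Q_x$, then $|x-y|\ge\ell(Q)/2$ and $0<x_d-y_d\le4\tau_k\le2^{3-k}|x-y|$. Thus $|K(x,y)|\le2^d\theta_k/|Q|$, which proves \eqref{e:DQ}.

\subsection{Dyadic truncations}
Define
\[ T_\sharp f(x)=\sup_{x\in P\in\mathcal D}\left(|T(f\chi_{(3P)^c})(x)|+D_P(x)\right),\qquad\mathcal Nf(x)=\sup_{x\in P\in\mathcal D}\ \sup_{z\in P}|T(f\chi_{(3P)^c})(z)|. \]

\begin{lemma}\label{l:grand}
The operator $\mathcal N$ is of weak type $(1,1)$, and $|Tf|+T_*f\lesssim T_\sharp f+|f|$ almost everywhere.
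\end{lemma}
\begin{proof}
Let $P$ have center $c$, let $z,\xi\in P$, and let $y\in2^{j+1}P\setminus(2^jP\cup3P)$ with $j\ge1$. Then
\[ |K(z,y)-K(\xi,y)|+|K(y,z)-K(y,\xi)|\lesssim\frac{\omega_j+\chi_{\{|y_d-c_d|\le\ell(P)\}}}{|2^jP|}, \]
where $\omega_j=\omega(C2^{-j})$ for $j\ge j_0(d)$ and $\omega_j=1$ otherwise. Indeed, outside the indicated layer $z$ and $\xi$ lie on the same side of $y$, so for $j\ge j_0$ each difference vanishes or is covered by \eqref{e:smooth}. In the remaining cases we use the size bound.

The layer meets $2^{j+1}P$ in a $j$-plate that contains $P$ and has measure $2^{-j}|2^{j+1}P|$. Since $\sum\omega_j<\infty$, H\"ormander's condition holds and $T$ is of weak type $(1,1)$, as in \cite[Lemma 3.1]{hr}. Let $M_j$ be the maximal operator over $j$-plates and let $\tilde M=\sum_{j\ge0}2^{-j}M_j$. By a linear change of variables, all $M_j$ have the same weak $(1,1)$ norm. The inclusion $\{\tilde Mf>\lambda\}\subset\bigcup_j\{M_jf>2^{j/2}\lambda/4\}$ then shows that $\tilde M$ is of weak type $(1,1)$. For $x,z\in P$ and almost every $\xi\in P$,
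\[ |T(f\chi_{(3P)^c})(z)|\le C\tilde Mf(x)+|Tf(\xi)|+|T(f\chi_{3P})(\xi)|. \]
Averaging square roots in $\xi$ and applying Kolmogorov's inequality gives $\mathcal Nf\lesssim\tilde Mf+(M|Tf|^{1/2})^2$. As $M$ is bounded on $L^{2,\infty}$, the first assertion follows.

Given $x$ and $r>0$, let $P\ni x$ be the largest dyadic cube with $3P\subset\{y:|x-y|\le r\}$. The truncation at radius $r$ differs from $T(f\chi_{(3P)^c})(x)$ by at most the sum of $D_Q(x)$ over boundedly many ancestors $Q$ of $P$. Hence $T_*f\lesssim T_\sharp f$.

Finally, let $v_j=\sum_{\ell(P)=2^{-j}}\chi_PT(f\chi_{3P})$, so that $|Tf-v_j|\le T_\sharp f$. The sequence $v_j$ is bounded in $L^2$, and $\limsup_j\int_Q|v_j|^2\lesssim\int_Q|f|^2$ for every $Q\in\mathcal D$. A weak limit point $v$ therefore satisfies $|v|\lesssim|f|$ and $|Tf-v|\le T_\sharp f$ almost everywhere.
\end{proof}

\subsection{Balanced and unbalanced cubes}
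Fix $C_1=C_1(d)\ge1$ such that $|\{Mv>C_1\lambda\}|\le2^{-d-1}\lambda^{-1}\norm{v}_1$ for all $v$ and $\lambda>0$, and put $A=2\cdot9^dC_1$. A cube $Q\in\mathcal D$ is \emph{balanced} if $h(9Q)\le Ah(Q^\flat)$, and \emph{unbalanced} otherwise. On a balanced cube, two-sided averages are controlled by one-sided ones. Unbalanced cubes are rare at each level, in the following sense. For $0<\alpha\le\beta$ let
\[ \mathcal D[\alpha,\beta]=\{Q\in\mathcal D:\ h(9Q)\ge\alpha|Q|,\ \ h(Q^\flat)\le\beta|Q|\}. \]

\begin{lemma}\label{l:unbal}
The unbalanced cubes in $\mathcal D[\alpha,\beta]$ form a $C\log(2\beta/\alpha)$-Carleson family.
\end{lemma}
\begin{proof}
For $\lambda>0$, let $\mathcal U_\lambda$ consist of the $Q\in\mathcal D$ with $h(Q^\flat)\le\lambda|Q|$ and $h(9Q)>\frac A2\lambda|Q|$. For such a cube put $P_Q=Q-2\ell(Q)e_d\subset Q^\flat\cap5Q$ and
\[ E_Q=\{x\in\tfrac12P_Q:\ M(h\chi_{P_Q})(x)\le C_1\lambda\}. \]
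Then $|E_Q|\ge2^{-d-1}|Q|$. Suppose that $Q,Q_1\in\mathcal U_\lambda$, that $\ell(Q_1)\le\ell(Q)/64$, and that $x\in E_Q\cap E_{Q_1}$. Then $x\in9Q_1\subset P_Q$, so $h(9Q_1)\le9^dC_1\lambda|Q_1|$, a contradiction. The sets $E_Q\subset5Q$ thus have overlap at most six, and $\mathcal U_\lambda$ is $C$-Carleson.

Now let $Q\in\mathcal D[\alpha,\beta]$ be unbalanced and put $\mu=\max\{h(Q^\flat)/|Q|,\alpha/A\}$. Then $\alpha/A\le\mu\le\beta$ and $h(9Q)\ge A\mu|Q|$. Hence $Q\in\mathcal U_\lambda$, where $\lambda$ is the power of two in $[\mu,2\mu)$. At most $C\log(2\beta/\alpha)$ values of $\lambda$ occur.
\end{proof}

\begin{proposition}\label{p:dom}
Let $Q_0\in\mathcal D$ and $\supp f\subset3Q_0$. There is a family $\mathcal Q$ of dyadic subcubes of $Q_0$ such that $T_\sharp f\lesssim\sum_{Q\in\mathcal Q}\Delta_Q$ on $Q_0$, and
\begin{equation}\label{e:level}
\mathcal Q\cap\mathcal D[\alpha,\beta]\ \text{ is }C\log(2\beta/\alpha)\text{-Carleson whenever }0<\alpha\le\beta.
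\end{equation}
\end{proposition}
\begin{proof}
We assign successors to each $Q\in\mathcal D$. If $Q$ is unbalanced, they are its children. If $Q$ is balanced, they are the maximal dyadic $P\subset Q$ with
\[ \sup_P|T(f\chi_{3Q\setminus3P})|+\avg{h}_{3P}>C_0\avg{h}_{3Q}. \]
These cubes lie in the set where $\mathcal N(f\chi_{3Q})+M(f\chi_{3Q})>C_0\avg{h}_{3Q}$. By Lemma \ref{l:grand} we can fix $C_0$ so that they cover at most half of $Q$. Let $\mathcal Q$ consist of $Q_0$ and its iterated successors. Removing its successors from each balanced member of $\mathcal Q$ leaves pairwise disjoint sets, so the balanced members form a $2$-Carleson family. Together with Lemma \ref{l:unbal}, this gives \eqref{e:level}.

Let $Q\in\mathcal Q$ and let $P\subset Q$ be dyadic. We claim that, on $P$,
\begin{align*}
|T(f\chi_{3Q\setminus3P})|+D_P&\lesssim\Delta_Q&&\text{if $P$ lies in no successor of $Q$,}\\
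|T(f\chi_{3Q\setminus3P})|&\lesssim\Delta_Q&&\text{if $P$ is a successor of $Q$.}
\end{align*}
If $Q$ is unbalanced, the first line concerns only $P=Q$ and is \eqref{e:DQ}. If $Q$ is balanced, then $D_P\lesssim\avg{h}_{3P}$ and the stopping rule bound its left side by a multiple of $\avg{h}_{3Q}\lesssim h(Q^\flat)/|Q|\le\Delta_Q$. The second line follows from the first, applied to the parent of $P$.

Now let $x\in P\subset Q_0$, and let $Q_0\supsetneq\dots\supsetneq Q_m$ be the members of $\mathcal Q$ containing $P$. Then
\[ f\chi_{(3P)^c}=\sum_{j<m}f\chi_{3Q_j\setminus3Q_{j+1}}+f\chi_{3Q_m\setminus3P}, \]
and the claim gives $|T(f\chi_{(3P)^c})(x)|+D_P(x)\lesssim\sum_{j\le m}\Delta_{Q_j}(x)$. Cubes $P\supsetneq Q_0$ contribute zero to $T_\sharp f(x)$.
\end{proof}

\subsection{Splitting by angle}
For $k\ge0$ and $0<\delta\le1$, define the function
\[ S_{k,\delta}=\sum_{Q\in\mathcal Q}\ \sum_{\substack{B\in\mathcal P_k(Q)\\ h(B^\flat)\ge\delta h(Q^\flat)}}\frac{h(B^\flat)}{|Q|}\chi_B. \]
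The plates omitted from this sum contribute at most $\delta S_{0,1}$. Consequently, for any choice of $\delta_k\in(0,1]$,
\begin{equation}\label{e:split}
|Tf|+T_*f\lesssim|f|+\sum_{k\ge0}\theta_k\left(S_{k,\delta_k}+\delta_kS_{0,1}\right)\qquad\text{a.e.\ on }Q_0.
\end{equation}
All our upper bounds follow from \eqref{e:split} and the next proposition, which is proved in Section \ref{s:hard}.

\begin{proposition}\label{p:plates}
Let $1<q<p<\infty$, and suppose that $w$ and $\sigma=w^{1-p'}$ are weights. Put $H=[\sigma]_\infty^{1/p}+[w]_\infty^{1/p'}$. With constants independent of $k$,
\begin{align}
\norm{S_{k,1}}_{L^p(w)}&\lesssim[w]_{\Apup}^{1/p}\,H\norm{h}_{L^p(w)},\label{e:P1}\\
\norm{S_{k,1}}_{L^p(w)}&\lesssim(1+k)\,[w]_{p,2^{-k-6}}^{1/p}\,H\norm{h}_{L^p(w)},\label{e:P2}\\
\norm{S_{k,2^{-k}}}_{L^p(w)}&\lesssim(1+k)\,2^{-k(1-q/p)}\,[w]_{\Aqup}\norm{h}_{L^p(w)}.\label{e:P3}
\end{align}
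\end{proposition}

\section{Hard part: plates of a fixed shape}\label{s:hard}
Fix $k$ and $\delta$. In this section a plate means a $k$-plate, and no implicit constant depends on $k$ or $\delta$. Put $\phi=h/\sigma$ and normalize so that $\norm{\phi}_{L^p(\sigma)}=\norm{h}_{L^p(w)}=1$. By duality and monotone convergence, it suffices to estimate finite partial sums of $\int S_{k,\delta}\,gw$, where $g\ge0$ and $\norm{g}_{L^{p'}(w)}=1$.

\subsection{Reduction to a tree}
Consider the $3^d$ dyadic grids
\[ \{2^j([0,1)^d+m+(-1)^j\zeta):\ j\in\mathbb Z,\ m\in\mathbb Z^d\},\qquad\zeta\in\{0,\tfrac13,\tfrac23\}^d. \]
Every cube of side less than $2^j/3$ lies in a cube of side $2^j$ from one of them. Apply the map $(x',x_d)\mapsto(x',2^{-k}x_d)$ and separate the scales $j$ modulo $7$. This produces $7\cdot3^d$ trees of plates. In each tree a plate has $L^d$ children, where $L=2^7$.

Let $B\in\mathcal P_k(Q)$ occur in $S_{k,\delta}$. One of the trees contains a plate $R\supset9B$ of width $32\ell(Q)$, and the children of $R$ have width $\ell(Q)/4$. Among the children meeting $B^\flat$, choose $R^-$ with the largest integral of $h$. Among those meeting $B$, choose $R^+$ with the largest integral of $gw$. (For plates, the signs will always denote these chosen children.) Then
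\[ \frac{h(B^\flat)}{|Q|}\int_Bgw\lesssim\frac{h(R^-)}{\ell(R)^d}\int_{R^+}gw. \]
We have $B\cup B^\flat\subset7B$, so $3R^\pm\subset8B$. Also, $R^-$ lies below $R^+$ with a vertical gap of at least $\tau(B)/2$. Writing $Q_R=Q$, we obtain the following properties.
\begin{itemize}
\item[(R1)] $3R^\pm\subset R$.
\item[(R2)] $R^\pm\subset I^\pm_\gamma$ with $\gamma=2^{-k-6}$, for a cube $I$ of side $\ell(R)/2$.
\item[(R3)] $Q_R\in\mathcal Q$ meets $R$, has side $\ell(R)/32$, and satisfies $\delta h(Q_R^\flat)\lesssim h(R^-)\le h(9Q_R)$.
\end{itemize}
Split the sum into boundedly many parts according to the tree and to the positions of $R^-$ and $R^+$ inside $R$. Within one part, $R$ determines $R^\pm$ and arises from boundedly many $B$, of which we keep one. We are left with a tree $\mathcal T$ and a finite family $\mathcal R\subset\mathcal T$, and we may assume that $h(R^-)>0$ for $R\in\mathcal R$. For $\mathcal E\subset\mathcal R$ put
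\[ \Sigma(\mathcal E)=\sum_{R\in\mathcal E}\frac{h(R^-)}{\ell(R)^d}\int_{R^+}gw=\sum_{R\in\mathcal E}a(R)\,\avg{\phi}_{\sigma,R^-}\avg{g}_{w,R^+}\,\sigma(R^-)^{1/p}w(R^+)^{1/p'}, \]
where, by (R2),
\begin{equation}\label{e:aR}
a(R):=\frac{w(R^+)^{1/p}\sigma(R^-)^{1/p'}}{\ell(R)^d}\lesssim[w]_{p,2^{-k-6}}^{1/p}\le[w]_{\Apup}^{1/p}.
\end{equation}
We have to estimate $\Sigma(\mathcal R)$.

\subsection{Stopping plates and levels}
Construct $\mathcal F\subset\mathcal T$ by starting from the maximal members of $\mathcal R$ and adding, below each selected $F$, the maximal $P\in\mathcal T$ with $\avg{\phi}_{\sigma,P}>2\avg{\phi}_{\sigma,F}$. Construct $\mathcal G$ in the same way from $g$ and $w$. The plates added below $F$ carry at most half of $\sigma(F)$. This and the martingale maximal inequality give, for $P\in\mathcal T$,
\begin{equation}\label{e:principal}
\sum_{F\in\mathcal F,\,F\subset P}\sigma(F)\le2\sigma(P),\qquad\sum_{F\in\mathcal F}\avg{\phi}_{\sigma,F}^p\,\sigma(F)\lesssim1,\qquad\sum_{G\in\mathcal G}\avg{g}_{w,G}^{p'}\,w(G)\lesssim1.
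\end{equation}
Let $F(R)$ be the smallest member of $\mathcal F$ containing $R^-$, and $G(R)$ the smallest member of $\mathcal G$ containing $R^+$. Then $\mathcal R$ is the union, over $a\in2^{\mathbb Z}$ and integers $m\ge0$, of the families
\[ \mathcal R_{a,m}=\Big\{R\in\mathcal R:\ a<a(R)\le2a,\quad2^{-m}<\frac{\avg{\phi}_{\sigma,R^-}}{\avg{\phi}_{\sigma,F(R)}}\le2^{1-m}\Big\}. \]
Until Section \ref{ss:end} we fix $a$ and $m$ and write $\mathcal E=\mathcal R_{a,m}$. We say that $R\in\mathcal E$ has \emph{level} $i\in\mathbb Z$, and write $R\in\mathcal E_i$, if $2^i\le\avg{\sigma}_{R^-}<2^{i+1}$. Since $|R^\pm|\sim2^{-k}\ell(R)^d$, the level determines both averages:
\begin{equation}\label{e:both}
\avg{\sigma}_{R^-}\sim2^i,\qquad\avg{w}_{R^+}\sim(2^ka)^p\,2^{-i(p-1)},\qquad R\in\mathcal E_i.
\end{equation}
Finally, allowing $[w]_{\Apup}=\infty$, set
\[ N=\min\left\{2^k,\ 1+a^{-1}[w]_{\Apup}^{1/p}\right\},\qquad\Lambda=\log(2N/\delta). \]

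\subsection{Counting plates in a column}
The following lemma is the source of the uniformity in $k$.

\begin{lemma}\label{l:count}
Let $P\in\mathcal T$, $i\in\mathbb Z$ and $\ell>\tau(P)$. At most $CN$ plates $R\in\mathcal E_i$ with $R\subset P$ have width $\ell$ and a given base.
\end{lemma}
\begin{proof}
List these plates as $R_1,\dots,R_n$ from bottom to top. Comparing thicknesses gives $n\le2^k$. Let $j_0=\lceil n/2\rceil$. Take the cube $I$ of side $2\ell$ whose center lies over the center of the base, at a height separating $R_{j_0}^-$ from $R_{j_0}^+$. Then $R_j^-\subset I^-$ for $j\le j_0$ and $R_j^+\subset I^+$ for $j\ge j_0$. By \eqref{e:both}, the masses $\sigma(R_j^-)$ are comparable to one another, and so are the masses $w(R_j^+)$. Therefore
\[ [w]_{\Apup}^{1/p}\gtrsim\ell^{-d}w(I^+)^{1/p}\sigma(I^-)^{1/p'}\gtrsim n\,a(R_{j_0})\ge na.\qedhere \]
\end{proof}

\subsection{Packing at one level}
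\begin{lemma}\label{l:one}
For every $i$, every $\mathcal E'\subset\mathcal E_i$ and either choice of sign,
\begin{equation}\label{e:one}
\sum_{R\in\mathcal E'}|R^\pm|\lesssim\Lambda\Big|\bigcup_{R\in\mathcal E'}R^\pm\Big|.
\end{equation}
The same holds with $\sigma$ in place of Lebesgue measure for the plates $R^-$, and with $w$ for the plates $R^+$.
\end{lemma}
\begin{proof}
For a subfamily of $\mathcal E_i$, consider the condition
\begin{equation}\label{e:carl}
\sum_{R\subset P}|R|\lesssim\Lambda|P|\qquad\text{for all }P\in\mathcal T.
\end{equation}
Since $R^\pm\subset P$ means that $R\subset P$ or $R^\pm=P$, this is equivalent to the same condition for the plates $R^-$, and also for the plates $R^+$. By passing to maximal plates, it implies \eqref{e:one} for all subsets of the subfamily. The weighted versions follow, because by \eqref{e:both} the averages over all plates involved, including the maximal ones, are comparable. It thus suffices to prove \eqref{e:carl} for $\mathcal E_i$.

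We first prove it for the plates $R\in\mathcal E_i$ with a fixed value $F(R)=F$. For these,
\[ \frac{h(R^-)}{|Q_R|}=\avg{\phi}_{\sigma,R^-}\avg{\sigma}_{R^-}\frac{|R^-|}{|Q_R|}\sim2^{i-m-k}\avg{\phi}_{\sigma,F}=:\lambda. \]
By (R3), $Q_R\in\mathcal Q\cap\mathcal D[c\lambda,C\lambda/\delta]$, and by \eqref{e:level} this family is $C\log(2/\delta)$-Carleson. Fix $P\in\mathcal T$.

If $R\subset P$ and $\ell(R)\le\tau(P)$, then $Q_R$ lies in a dyadic cube of side $\tau(P)$ that meets $P$. These cubes have total measure at most $3^d|P|$. The plates with $Q_R$ equal to a given $Q$ are disjoint and lie in $65Q$. Hence the plates with $\ell(R)\le\tau(P)$ contribute at most $C\log(2/\delta)|P|$ to \eqref{e:carl}.

Next consider the plates with $\ell(R)>\tau(P)$ in the $n$-th generation below $P$. That generation has $L^n$ plates over each base, and by Lemma \ref{l:count} at most $CN$ of them belong to $\mathcal E_i$. The total contribution is at most
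\[ \sum_{n\ge0}\min\{1,CNL^{-n}\}|P|\lesssim\log(2N)|P|. \]
This proves \eqref{e:carl} for fixed $F$.

To sum in $F$, let $P=R_0^-$ with $R_0\in\mathcal E_i$. If $R^-\subset P$, then $F(R)=F(R_0)$ or $F(R)\subset P$. The weighted form of \eqref{e:one} for each fixed $F$, together with \eqref{e:principal}, gives
\[ 2^i\sum_{R\in\mathcal E_i,\,R^-\subset P}|R^-|\le\sum_{R\in\mathcal E_i,\,R^-\subset P}\sigma(R^-)\lesssim\Lambda\Big(\sigma(P)+\sum_{F\subset P}\sigma(F)\Big)\lesssim\Lambda2^i|P|. \]
For a general $P\in\mathcal T$, apply this to the maximal plates $R_0^-\subset P$ with $R_0\in\mathcal E_i$.
\end{proof}

Let $M_{\mathcal T}$ be the maximal operator over $\mathcal T$, and let $P$ be any box. Summing \eqref{e:one} over the levels and using \eqref{e:LlogL}, we get
\begin{equation}\label{e:ent}
\sum_{R\in\mathcal E,\,R^-\subset P}\sigma(R^-)\lesssim\Lambda\sum_i2^i\left|\{x\in P:M_{\mathcal T}(\sigma\chi_P)(x)\ge2^i\}\right|\lesssim\Lambda\Ent(\sigma,P).
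\end{equation}
The averages of $w$ in \eqref{e:both} also form a geometric sequence, so the same bound holds for $w$ and $R^+$.

\subsection{Packing at all levels}
The constant $[\sigma]_\infty$ controls the entropy on cubes, whereas we need a bound on plates that does not depend on their shape. We obtain it from a second application of Lemma \ref{l:count}.

\begin{lemma}\label{l:all}
For every $P\in\mathcal T$,
\[ \sum_{R\in\mathcal E,\,R^-\subset P}\sigma(R^-)\lesssim\Lambda[\sigma]_\infty\sigma(P),\qquad\sum_{R\in\mathcal E,\,R^+\subset P}w(R^+)\lesssim\Lambda[w]_\infty w(P). \]
\end{lemma}
\begin{proof}
We prove the first estimate. The second has the same proof, by \eqref{e:both}.

Consider the maximal $W\in\mathcal T$ with $3W\subset P$. After a vertical dilation by $2^k$ they become Whitney cubes: on $2W$ the distance to the complement of $P$ is comparable to $\ell(W)$. The boxes $2W\subset P$ therefore have bounded overlap. If $R^-\subsetneq P$, then $3R^-\subset R\subset P$ by (R1), so $R^-$ lies in some $W$. The terms with $R^-=P$ or $R^-=W$ add up to at most $2\sigma(P)$. It remains to prove
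\begin{equation}\label{e:W}
\sum_{R\in\mathcal E,\,R\subset W}\sigma(R^-)\lesssim\Lambda[\sigma]_\infty\sigma(2W).
\end{equation}
Partition $W$ into congruent cubes $J$ of side $\tau(W)/L$. The cubes $5J$ lie in $2W$ and have bounded overlap. By \eqref{e:LlogL}, it suffices to bound the left side of \eqref{e:W} by $C\Lambda\sum_J\Ent(\sigma,J)$.

If $\ell(R)\le\tau(W)$, then $R^-$ lies in a single $J$, since both arise from repeated bisection of the sides of $W$. These terms are covered by \eqref{e:ent}, applied to each $J$.

Now consider the terms with $\ell(R)>\tau(W)$ for which $R^-$ is in the $n$-th generation below $W$, where $n\ge1$. This generation divides $W$ into columns $V$, each consisting of $L^n$ plates with a common base. Every column is a union of cubes $J$. Call $R^-\subset V$ \emph{light} if $\sigma(R^-)\le L^{-2n}\sigma(V)$, and \emph{heavy} otherwise. The light plates of generation $n$ have total mass at most $L^{-n}\sigma(W)$. Summed over $n$, this is at most $\sigma(W)\le\sum_J\Ent(\sigma,J)$.

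The heavy plates in $V$ have masses between $L^{-2n}\sigma(V)$ and $\sigma(V)$, so they involve at most $Cn$ levels. Their parents have a common base and width. By Lemma \ref{l:count}, there are at most $CnN$ of them. Each one fills at most the fraction $L^{1-n}$ of any cube $J$. The union $E_n$ of all heavy plates of generation $n$ therefore satisfies
\[ |E_n\cap J|\lesssim nNL^{-n}|J|\lesssim N4^{-n}|J|. \]
Splitting $E_n\cap J$ according to whether $\sigma\le2^n\avg{\sigma}_J$, we find
\[ \sigma(E_n\cap J)\le\min\{1,CN2^{-n}\}\,\sigma(J)+\sigma\left(\{x\in J:\sigma(x)>2^n\avg{\sigma}_J\}\right). \]
The sum over $n$ is at most $C\log(2N)\sigma(J)+C\Ent(\sigma,J)\lesssim\Lambda\Ent(\sigma,J)$. This proves \eqref{e:W}.
\end{proof}

\subsection{Summation over the stopping plates}
\begin{lemma}\label{l:sum}
We have $\Sigma(\mathcal R_{a,m})\lesssim2^{-m}a\Lambda\big([\sigma]_\infty^{1/p}+[w]_\infty^{1/p'}\big)$.
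\end{lemma}
\begin{proof}
We consider only the pairs $(F,G)$ that occur as $(F(R),G(R))$ with $R\in\mathcal E$. For such a pair, let $s_i$ and $t_i$ be the sums of $\sigma(R^-)$ and of $w(R^+)$ over the corresponding $R\in\mathcal E_i$. Put $s(F,G)=\max_is_i$ and $t(F,G)=\max_it_i$. By \eqref{e:both}, $s_i\sim\kappa_it_i$ with $\kappa_i=2^{ip}(2^ka)^{-p}$. Hence
\[ \sum_is_i^{1/p}t_i^{1/p'}\lesssim\sum_i\min\left\{\kappa_i^{1/p}t(F,G),\ \kappa_i^{-1/p'}s(F,G)\right\}\lesssim s(F,G)^{1/p}\,t(F,G)^{1/p'}. \]
H\"older's inequality within each level now gives
\begin{equation}\label{e:pairs}
\Sigma(\mathcal E)\lesssim2^{-m}a\sum_{(F,G)}\avg{\phi}_{\sigma,F}\avg{g}_{w,G}\,s(F,G)^{1/p}\,t(F,G)^{1/p'}.
\end{equation}

Consider first the pairs with $\ell(G)\le\ell(F)$. We claim that each $G$ occurs in at most two of them. Let $R$ produce such a pair. If $G=R^+$, then $R$ is the parent of $G$, and $F=F(R)$ is determined. Otherwise $R^-\subset R\subset G$. Then $F$ meets $G$, so $F\supset G\supset R^-$, and $F$ is the smallest member of $\mathcal F$ containing $G$. This proves the claim.

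Lemma \ref{l:one} gives $t(F,G)\lesssim\Lambda w(G)$, and Lemma \ref{l:all} gives $\sum_Gs(F,G)\lesssim\Lambda[\sigma]_\infty\sigma(F)$. By H\"older's inequality and \eqref{e:principal}, these pairs contribute to the sum in \eqref{e:pairs} at most a constant times
\[ \Big(\Lambda[\sigma]_\infty\sum_F\avg{\phi}_{\sigma,F}^p\,\sigma(F)\Big)^{1/p}\Big(\Lambda\sum_G\avg{g}_{w,G}^{p'}\,w(G)\Big)^{1/p'}\lesssim\Lambda[\sigma]_\infty^{1/p}. \]
Among the pairs with $\ell(F)<\ell(G)$, each $F$ occurs at most twice, for the same reason. Here we use $s(F,G)\lesssim\Lambda\sigma(F)$ and $\sum_Ft(F,G)\lesssim\Lambda[w]_\infty w(G)$, and obtain $\Lambda[w]_\infty^{1/p'}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:plates}}\label{ss:end}
We sum Lemma \ref{l:sum} over $m\ge0$ and over the values $a\in2^{\mathbb Z}$ allowed by \eqref{e:aR}. For $\delta=1$ we have $\Lambda\lesssim\log(2+a^{-1}[w]_{\Apup}^{1/p})$, so $\sum_aa\Lambda\lesssim[w]_{\Apup}^{1/p}$. This proves \eqref{e:P1}. The bound $\Lambda\lesssim1+k$ proves \eqref{e:P2}.

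For \eqref{e:P3} we have $\delta=2^{-k}$, and again $\Lambda\lesssim1+k$. Let $r=(p-1)/(q-1)>1$, so that $\sigma^r=w^{1-q'}$, and put $\rho(R)=\avg{\sigma^r}_{R^-}^{1/r}/\avg{\sigma}_{R^-}\ge1$. By (R2),
\[ a(R)^p\rho(R)^{p-1}=\frac{|R^-|^{p-q}}{\ell(R)^{dp}}\,w(R^+)\Big(\int_{R^-}w^{1-q'}\Big)^{q-1}\lesssim2^{-k(p-q)}[w]_{\Aqup}=:a_*^p. \]
Thus only $a\lesssim a_*$ occur, and $\rho(R)\lesssim(a_*/a)^{p'}$ on $\mathcal R_{a,m}$. The function $(\sigma/\avg{\sigma}_{R^-})^{r-1}$ has mean $\rho(R)^r$ with respect to the probability measure $\sigma\,dx/\sigma(R^-)$ on $R^-$. Jensen's inequality therefore gives
\[ \Ent(\sigma,R^-)\lesssim\log(2+a_*/a)\,\sigma(R^-),\qquad R\in\mathcal R_{a,m}. \]
Applying \eqref{e:ent} to the maximal plates $R^-\subset P$, we see that the first estimate of Lemma \ref{l:all} holds with $\log(2+a_*/a)$ in place of $[\sigma]_\infty$. The same replacement can then be made in Lemma \ref{l:sum}. Lemma \ref{l:FW}, with exponent $q$, gives $[w]_\infty\lesssim[w]_{\Aqup}$. Hence
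\[ \Sigma(\mathcal R)\lesssim(1+k)\sum_{a\lesssim a_*}a\left(\log^{1/p}(2+a_*/a)+[w]_{\Aqup}^{1/p'}\right)\lesssim(1+k)\,a_*[w]_{\Aqup}^{1/p'}, \]
which is \eqref{e:P3}.\qed

\section{The one-sided $A_2$ theorem in every dimension}
Let $f$ be bounded with compact support. For large $n$, each of the $2^d$ dyadic cubes $Q_0$ of side $2^n$ with a vertex at the origin satisfies $\supp f\subset3Q_0$. We apply \eqref{e:split} and Proposition \ref{p:plates} on each of them and let $n\to\infty$. It remains to choose $\delta_k$ and to sum in $k$.

\begin{proof}[Proof of Theorem \ref{thm:A2}]
Take $\delta_k=1$. The first inequality in \eqref{e:A2} follows from \eqref{e:P1} and \eqref{e:theta}. The second follows from Lemma \ref{l:FW}, since $\frac1p+\frac{p'-1}p=\frac1{p-1}$.

For $d=1$, optimality is proved in \cite{lerner26,wuxie}. For $d\ge2$ the usual power weights suffice, because $[w]_{\Apup}\le2^p[w]_{A_p}$. Let $\Omega\ne0$ be smooth, of mean zero, and supported in the open upper hemisphere. For $0<s<1$ take $w=|x|^{(d-s)(p-1)}$ and $f=|x|^{s-d}\chi_{\{|x|<1\}}$. Then $[w]_{A_p}\sim s^{1-p}$ and $\norm{f}_{L^p(w)}^p\sim1/s$. On a fixed cone, outside a fixed ball, $|T_\Omega f(x)|\gtrsim s^{-1}|x|^{-d}$, and so $\norm{T_\Omega f}_{L^p(w)}^p\gtrsim s^{-p-1}$. After approximating $f$ by bounded functions, we get
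\[ \norm{T_\Omega}_{L^p(w)}\gtrsim1/s\gtrsim[w]_{\Apup}^{1/(p-1)}. \]
The same computation for the adjoint and the exponent $p'$ shows that $\norm{T_\Omega}_{L^p(v)}\gtrsim1/s$ for $v=|x|^{s-d}$. Since $[v]_{\Apup}\lesssim[v]_{A_1}\sim1/s$, the exponent is also at least one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}(a)]
As $[w]_{\Aqup}$ decreases with $q$, we may assume $q>1$. Take $\delta_k=2^{-k}$. The sequence $\theta_k$ is bounded and the right side of \eqref{e:P3} is summable in $k$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:char}]
Take $\delta_k=1$. If $\omega(t)=Ct^\ep$, then $\theta_k\lesssim2^{-k\ep}$ by \eqref{e:theta}. Condition \eqref{e:char} with $\eta=p\ep/2$ gives $[w]_{p,2^{-k-6}}^{1/p}\le C(w)2^{k\ep/2}$, and $H<\infty$ by Lemma \ref{l:FW}. Now sum \eqref{e:P2}.
\end{proof}

\section{Necessary conditions and counterexamples}
\subsection{Necessity}
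We prove Theorem \ref{thm:jump}(b) and the necessity of \eqref{e:char} together. For a cube $I$, choose a smooth $\psi_I$ with $\chi_I\le\psi_I\le\chi_{2I}$ and $|\nabla\psi_I|\lesssim1/\ell(I)$. For $0\le\ep\le1$, let $T_I$ be the integral operator with kernel
\[ K_I(x,y)=\frac{\psi_I(x)\psi_I(y)}{|I|}\Big(\frac{x_d-y_d}{\ell(I)}\Big)^\ep\quad\text{for }x>y,\qquad K_I(x,y)=0\quad\text{otherwise}. \]
This kernel is bounded by $C/|I|$ and supported in $2I\times2I$. It follows that $T_I$ is an upward-mapping CZO with constants independent of $I$. For $\ep=0$ it has modulus $Ct$, and for $\ep>0$ it is standard with modulus $Ct^\ep$.

The function $f=\min\{\sigma,n\}\chi_{I_\gamma^-}$ satisfies $\int f^pw\le\int f$, and $T_If\ge\gamma^\ep|I|^{-1}\int f$ on $I_\gamma^+$, where $0^0=1$. Letting $n\to\infty$ gives
\[ \norm{T_I}_{L^p(w)}\ge\gamma^\ep|I|^{-1}w(I_\gamma^+)^{1/p}\sigma(I_\gamma^-)^{1/p'}. \]
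If $w\notin\Apup$, take $\ep=\gamma=0$. If \eqref{e:char} fails for some $\eta$, take $\ep=\min\{1,\eta/p\}$. In both cases there are cubes $I_j$ with $\norm{T_{I_j}}_{L^p(w)}\ge4^j$. The operator $\sum_{j\ge1}2^{-j}T_{I_j}$ belongs to the class under consideration. Since all the kernels are nonnegative, it is unbounded on $L^p(w)$.\qed

\subsection{Weights that decay exponentially}\label{ss:counter}
Let $d\ge2$ and $w(x)=e^{-x_d}v(x')$. For a cube $I$ with base $I'$ and side $\ell$, integration in $x_d$ gives
\begin{equation}\label{e:product}
|I|^{-p}w(I^+_\gamma)\sigma(I^-_\gamma)^{p-1}\lesssim\frac{e^{-2\gamma\ell}}{(1+\ell)^p}\,\avg{v}_{I'}\avg{v^{1-p'}}_{I'}^{p-1},
\end{equation}
and the two sides are comparable when $\gamma=0$. So $w\in\Apup$ exactly when the $A_p$ product of $v$ on $I'$ is at most $C(1+\ell)^p$. This holds for
\[ v_1(x')=(1+|x'|)^{1-d-p}\qquad\text{and}\qquad v_2(x')=(1+|x'|)^{dp-d+1}. \]
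Indeed, if $\ell\le1$ or if $I'$ is at distance at least $\ell$ from the origin, both functions are comparable to constants on $I'$. In the remaining case we use that $v_1$ and $v_2^{1-p'}$ are integrable on $\R^{d-1}$. The two $A_p$ products are then bounded by constant multiples of
\[ \ell^{1-d}\,\ell^{d+p-1}=\ell^p\qquad\text{and}\qquad\ell^{dp-d+1}\,\ell^{(1-d)(p-1)}=\ell^p. \]

\begin{proof}[Proof of Theorem \ref{thm:jump}(c)]
We have just seen that $w=e^{-x_d}v_1\in\Apup$. Suppose that $\Omega(e',0)\ne0$ for a unit vector $e'$. After multiplying $\Omega$ by a constant, we may assume that this value is positive. By continuity, there are an open cone $\Gamma\subset\R^{d-1}$ containing $-e'$ and a number $r_0>1$ such that $\operatorname{Re}K(x,y)\gtrsim|y'|^{-d}$ whenever
\[ x\in X=[0,1]^{d-1}\times(1,2),\qquad y\in Y=\{y:\ y'\in\Gamma,\ |y'|>r_0,\ 0<y_d<1\}. \]
For large $r$, let $f_r(y)=|y'|\chi_{Y\cap\{|y'|<r\}}(y)$. Then
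\[ \norm{f_r}_{L^p(w)}^p\sim\int_{Y\cap\{|y'|<r\}}|y'|^{1-d}\,dy\sim\log r,\qquad|T_\Omega f_r|\gtrsim\log r\quad\text{on }X. \]
Hence $\norm{T_\Omega f_r}_{L^{p,\infty}(w)}/\norm{f_r}_{L^p(w)}\gtrsim(\log r)^{1/p'}\to\infty$.
\end{proof}

The weight $w=e^{-x_d}v_2\in\Apup$ gives the counterexample for the maximal function mentioned in the introduction. Let $M^\uparrow f(x)=\sup\avg{|f|}_{I^-}$, the supremum being over cubes centered at $x$. For $1<x_d<2$ we have $M^\uparrow\chi_{[0,1]^d}(x)\gtrsim(1+|x'|)^{-d}$, and therefore
\[ \int\big(M^\uparrow\chi_{[0,1]^d}\big)^pw\gtrsim\int_{\R^{d-1}}(1+|x'|)^{1-d}\,dx'=\infty. \]

Finally, take $v(x')=v_2(x')\log(e+|x'|)$. The computation above bounds its $A_p$ product on $I'$ by $C(1+\ell)^p\log(e+\ell)$, and this order is attained on large cubes centered at the origin. By \eqref{e:product}, the weight $w=e^{-x_d}v$ is not in $\Apup$, while
\[ [w]_{p,\gamma}\lesssim\sup_{\ell>0}e^{-2\gamma\ell}\log(e+\ell)\lesssim\log(1/\gamma),\qquad0<\gamma<\tfrac12. \]
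So $w$ satisfies \eqref{e:char}, which completes the proof of Theorem \ref{thm:char}.

\end{document}
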